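\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question*}{Question}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{CA}{Corollary A}
\newtheorem*{CB}{Corollary B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}

\title{Recognizing families of curves from their closed fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

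\begin{document}

\begin{abstract}
Let $S$ be a smooth variety over a number field. We prove that an extension of $\pi_1(S)$ by a profinite group is the fundamental group of a family of hyperbolic curves as soon as its restriction to every closed point is the fundamental group of a hyperbolic curve. It follows that the section conjecture for $\mc{M}_{g,n}$ over number fields implies Grothendieck's conjecture on morphisms from varieties to $\mc{M}_{g,n}$. As a special case, the section conjecture for curves over finitely generated fields of characteristic $0$ reduces to number fields, without the Bombieri--Lang conjecture.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is a number field and $S$ is a smooth, geometrically connected variety over $k$. The absolute Galois group of a field $F$ is denoted by $G_F$.

\subsection{Grothendieck's conjectures and moduli of curves}
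Grothendieck \cite{gro} predicted that morphisms to an anabelian variety can be read off from \'etale fundamental groups. His basic examples were hyperbolic curves and the moduli stacks $\mc{M}_{g,n}$. For morphisms from a point, the prediction is the section conjecture. For morphisms $S\to\mc{M}_{g,n}$, it asks us to construct a family of curves out of group theory.

Consider an arbitrary extension of profinite groups
\[1\to\Delta\to E\to\pi_1(S)\to1.\]
We call $E$ \emph{geometric} if it is isomorphic over $\pi_1(S)$ to $\pi_1(X)$ for some family of hyperbolic curves $X\to S$. For a closed point $s\in S$, pulling back along $G_{k(s)}\to\pi_1(S)$ gives an extension $E_s$ of $G_{k(s)}$. What separates the two forms of Grothendieck's prediction is the following.

\begin{question*}
Suppose that $E_s$ is geometric for every closed point $s$. Is $E$ geometric?
\end{question*}

The hypothesis provides a curve $X_s$ over each number field $k(s)$, and so a countable subset of the product of $S$ with a moduli space. It gives no bound on the heights of these points. The problem is to show that they lie on the graph of a morphism.

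\subsection{Known results}
Earlier work concerns the analogous problem in which a family $Y\to S$ is given and one looks for a section. Bresciani \cite[Definition 4.1]{bre} says that a fibration over a curve has the \emph{coherence property} if, after any quasi-finite base change, Galois sections with geometric specializations are generically geometric. He proves this for geometrically mordellic fibers assuming the weak Bombieri--Lang conjecture, and without that assumption for families of curves mapping nontrivially to a constant abelian variety. In the corresponding situations he reduces the section conjecture over finitely generated fields to number fields. Sa\"idi \cite{sai} had obtained this reduction for curves defined over $\bar\Q$, and in general under a hypothesis on Tate--Shafarevich groups.

The anabelian theorems of Tamagawa \cite{tam} and Mochizuki \cite{moc99} compare curves which are known to exist, and the monodromy criterion of Stix \cite{sti} extends a family which already exists generically. Boggi and Funar \cite{bf} study the isomorphism form of Grothendieck's conjecture for moduli stacks. More recently, the section conjecture has been announced for proper curves over $p$-adic fields \cite{oai} and for generic pointed curves \cite{lw}. We use neither of these two results.

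\subsection{New, unconditional results}
The question has a positive answer.

\begin{TA}
Let $E$ be an extension of $\pi_1(S)$ by a profinite group. Suppose that $E_s$ is geometric for every closed point $s$ of a dense open subset of $S$. Then $E$ is the fundamental group of a family of hyperbolic curves $X\to S$, which is unique up to isomorphism.
\end{TA}

We do not assume that the monodromy $\pi_1(S)\to\Out(\Delta)$ factors through the fundamental group of a moduli stack, nor even that the curves $X_s$ have the same genus. Both facts are part of the conclusion.

Let $Y$ be a connected Deligne--Mumford stack of finite type over $S$, and $\varphi$ a section of $\pi_1(Y)\to\pi_1(S)$. The image of $\varphi$ defines a pro-finite \'etale cover $Y_\varphi\to Y$. We say that $\varphi$ is \emph{geometric at} $t\in S(F)$ if $t$ lifts to $Y_\varphi(F)$. If $Y\to S$ has an exact homotopy sequence, this means that the specialization of $\varphi$ at $t$ comes from a rational point of $Y_t$. Write $\mc{M}_{g,[n]}$ for the stack of hyperbolic curves of genus $g$ with $n$ unordered cusps.

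\begin{TB}
Suppose that there is a representable, separated, quasi-finite $S$-morphism $Y\to S\times\prod_{i=1}^r\mc{M}_{g_i,[n_i]}$. If $\varphi$ is geometric at every closed point of $S$, then it is geometric at the generic point. If the morphism is moreover finite, $\varphi$ is induced by a section $S\to Y$.

In particular, a homomorphism $\pi_1(S)\to\pi_1(\mc{M}_{g,n,k})$ over $G_k$ is induced by a morphism $S\to\mc{M}_{g,n}$ if and only if its specializations at closed points are geometric.
\end{TB}

Besides moduli stacks, this covers successive fibrations in hyperbolic curves, their subvarieties, and ramified covers of these. For this class, and over number fields, it is an unconditional counterpart of \cite[Proposition 4.3]{bre}.

\subsection{Consequences for the section conjecture}
A Galois section of $\mc{M}_{g,n}$ over a number field is \emph{cuspidal} if it lies in the decomposition group of a closed point of the boundary of $\overline{\mc{M}}_{g,n}$. By the section conjecture for $\mc{M}_{g,n}$ we mean the statement that every Galois section is geometric or cuspidal.

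\begin{CA}
Assume the section conjecture for $\mc{M}_{g,n}$ over number fields. Let $\varphi:\pi_1(S)\to\pi_1(\mc{M}_{g,n,k})$ be a homomorphism over $G_k$ which is open, or which has at least one non-cuspidal specialization. Then $\varphi$ is induced by a morphism $S\to\mc{M}_{g,n}$.
\end{CA}

We can also remove the conjectures of Bombieri and Lang from \cite[Theorem A]{bre}. Specializations of a curve are understood as in \cite[\S1.3]{bre}.

\begin{CB}
Let $X$ be a hyperbolic curve over a finitely generated extension of $\Q$. If the specializations of $X$ over number fields satisfy the section conjecture, so does $X$.
\end{CB}

The corollaries are reductions: we do not prove the section conjecture over number fields.

\subsection{Discussion of contents}
Suppose that $S$ is a curve. We first construct the desired family modulo $p$. An ultraproduct of the curves $X_s$, in the spirit of Ax and Kochen, is a curve over the Witt vectors of a very large field $\kappa$. Its fundamental group is pulled back from $S$, so an anabelian theorem forces it to be invariant under all automorphisms of $\bar\kappa$ over the function field of $S$ modulo $p$. Its reduction therefore descends to the perfection of that function field. After removing powers of Frobenius, Szpiro's inequality bounds the resulting families independently of $p$, and this brings us back to characteristic $0$. This argument, in Sections \ref{modp} and \ref{alg}, is the main new idea.

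The anabelian theorem in question is due to Mochizuki \cite[Theorem 4.12]{moc03} when the residue field is $\bar\F_p$. We need transcendental residue fields, so Section \ref{local} gives a proof. Its strategy is that of \cite{moc99}. The use of Hilbert's irreducibility theorem and the deduction of Corollary B follow \cite{bre}.

The analogue of Theorem A for abelian varieties is related to the relative Fontaine--Mazur conjecture \cite{lz}. Our method does not reach it, since over a local field with algebraically closed residue field the Tate module does not determine an abelian variety.

\subsection{Conventions}
A hyperbolic curve of type $(g,n)$ over a scheme is the complement $X$ of a finite \'etale divisor of degree $n$ in a smooth, proper curve $\bar X$ with geometrically connected fibers of genus $g$, where $2g-2+n>0$. Good reduction refers to the pair formed by $\bar X$ and the divisor. We write $\Delta^{(\ell)}$ and $\Delta^{(p')}$ for the maximal pro-$\ell$ and prime-to-$p$ quotients of $\Delta$.

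\section{Realizations}

\subsection{Extensions as torsors}
Let $\Delta$ be the geometric fundamental group of a hyperbolic curve in characteristic $0$. It is finitely generated, and $\Delta,\Delta^{(\ell)},\Delta^{(p')}$ have trivial center. Extensions of $\pi_1(S)$ by $\Delta$ thus correspond to torsors $P$ on $S$ under the profinite group $\Out(\Delta)$. Write $\Out(\Delta)$ as the limit of a tower of finite quotients, all of which act on $\Delta^{\rm ab}/3$, and accordingly $P=\varprojlim_N P_N$. We denote by $P^{(\ell)}$ and $P^{(p')}$ the induced torsors under $\Out(\Delta^{(\ell)})$ and $\Out(\Delta^{(p')})$.

Only finitely many types $(g,n)$ have fundamental group $\Delta$. Let $\mc{M}$ be the disjoint union of the corresponding stacks $\mc{M}_{g,[n]}$. A curve $X\in\mc{M}(T)$ in characteristic $0$ defines a torsor $P_X$ on $T$, whose extension is $\pi_1(X)$. The torsors $P_X^{(\ell)},P_X^{(p')}$ are defined, compatibly with base change, whenever the relevant primes are invertible on $T$ \cite[Propositions 2.6, 2.7]{sti}.

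\begin{definition}
A \emph{realization} of $P$ at $t\in S(F)$ is a hyperbolic curve $X$ over the field $F$ together with an isomorphism $t^*P\simeq P_X$.
\end{definition}

Let $I_N\to S\times\mc{M}$ be the finite \'etale cover parametrizing isomorphisms $t^*P_N\simeq P_{X,N}$.

\begin{lemma}\label{fine}
Each $I_N$ is a scheme. Hence isomorphism classes of realizations at $t\in S(F)$ are the points of $\varprojlim I_N(F)$ over $t$.
\end{lemma}

\begin{proof}
An automorphism of a complex point of $I_N$ is an automorphism of $X$ acting trivially on $H_1(X,\Z/3)$. Having finite order, it acts trivially on $H_1(X,\Z)$. Its Lefschetz number is then $\chi(X)<0$, so it is the identity. Thus $I_N$ is an algebraic space, and it is finite over the product of $S$ with the coarse moduli scheme.
\end{proof}

\subsection{Results from the literature}

\begin{theorem}\label{known}\leavevmode
\begin{enumerate}[\rm(a)]
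\item \emph{(Mochizuki \cite{moc99})} For hyperbolic curves $X,X'$ over a finitely generated extension of $\Q$, every isomorphism $P_X\simeq P_{X'}$ comes from a unique isomorphism $X\simeq X'$.
\item \emph{(Sa\"idi--Tamagawa \cite{st})} Two hyperbolic curves over finite fields of characteristic $p$ with isomorphic geometrically prime-to-$p$ fundamental groups are isomorphic as schemes.
\item \emph{(Oda--Tamagawa \cite[Theorem 5.3]{tam})} A hyperbolic curve $X$ over a discretely valued field of residue characteristic different from $\ell$ has good reduction if and only if $P_X^{(\ell)}$ is unramified.
\item \emph{(Moret-Bailly, Stix \cite[Theorems 1.2, 2.10]{sti})} A hyperbolic curve $X$ over a dense open subset of $S$ extends to $S$, uniquely, if $P_X$ does.
\item \emph{(Kerz--Schmidt \cite[Proposition 4.1]{ks})} Let $T$ be regular, integral and of finite type over $\Z$. A finite \'etale cover of a dense open $U\subseteq T$ extends to a finite \'etale cover of $T$ if it does so on the normalization of every curve in $T$ which meets $U$.
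\end{enumerate}
\end{theorem}

The reference for (d) orders the cusps. If $P_X$ extends to $S$, so does the cover which orders them, and the statement above follows by \'etale descent.

\subsection{Hilbert irreducibility}
The next lemma is a variant of \cite[Lemma 4.7]{bre}.

\begin{lemma}\label{hilb}
Let $(T_N)$ be a cofiltered system of quasi-finite $S$-schemes. If every $T_N$ has a $k(s)$-point over every closed point $s$, then $\varprojlim T_N$ has a $k(S)$-point over the generic point.
\end{lemma}

\begin{proof}
Each $T_N$ has finitely many generic sections, so it suffices to find one. After shrinking $S$, we may assume that $T_{N,\rm red}$ is finite \'etale and split by a connected Galois cover $S'\to S$, and that $S$ is \'etale over $\mathbb{A}^d$. By Hilbert's theorem some point of $\mathbb{A}^d(k)$ has nonempty, irreducible preimage in $S'$. Its preimage $s\in S$ is a closed point whose decomposition group is the whole Galois group. A $k(s)$-point over $s$ therefore extends to a section.
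\end{proof}

\section{Mochizuki's theorem for large residue fields}\label{local}

In this section $K$ is a complete discretely valued field of characteristic $0$, whose residue field is algebraically closed of characteristic $p$.

\begin{proposition}\label{moch}
Let $X,X'$ be hyperbolic curves over $K$. Every isomorphism $\pi_1(X)\simeq\pi_1(X')$ over $G_K$ is induced by an isomorphism $X\simeq X'$ over $K$.
\end{proposition}

\subsection{Kummer classes}
Let $J,J'$ be abelian varieties over $K$ with semistable reduction, and $\beta:T_pJ\to T_pJ'$ a Galois-equivariant isomorphism. Let $\mc{J}$ be the identity component of the N\'eron model of $J$, and $\widehat{\mc{J}}$ its formal group. The quotient $T_pJ/T_p\widehat{\mc{J}}$ is an extension of two free $\Z_p$-modules with unramified, hence trivial, Galois action \cite[Expos\'e IX]{sga7}.

By Tate's theorem \cite[Theorem 4]{tate}, the Tate module is a fully faithful functor on $p$-divisible groups over $\mc{O}_K$. In particular $T_p\widehat{\mc{J}}$ has no nonzero equivariant map to $\Z_p$. Applying this to $\beta$ and $\beta^{-1}$, we get $\beta(T_p\widehat{\mc{J}})=T_p\widehat{\mc{J}}'$. So $\beta$ induces an isomorphism of formal groups, and an isomorphism
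\[\Lie\beta:\Lie\mc{J}\to\Lie\mc{J}'.\]
This construction is functorial and commutes with finite extensions of $K$.

Let $O$ be a strictly henselian discrete valuation ring dominating $\mc{O}_K$, with fraction field $L$. By semistability, $\mc{J}(O)$ has finite index in $J(L)$. Write $\delta_m$ for the Kummer map modulo $p^m$. Let $\partial$ be an $\mc{O}_K$-derivation of $O$, possibly zero, and let $i_0,i_1:O\to O[\epsilon]$ be the maps $f\mapsto f$ and $f\mapsto f+\epsilon\partial f$, where $\epsilon^2=0$. For $Q\in\mc{J}(O)$, set
\[\partial Q=i_1Q-i_0Q\in\Lie\mc{J}\otimes O.\]

\begin{lemma}\label{transfer}
For $Q\in\mc{J}(O)$ and $m\ge1$ there is $Q'\in\mc{J}'(O)$ such that $\delta_m(Q')=\beta\delta_m(Q)$ in $H^1(L,J'[p^m])$, and $\partial Q'\equiv(\Lie\beta)\partial Q$ modulo $p^m$.
\end{lemma}

\begin{proof}
We use flat cohomology. Put $H=\widehat{\mc{J}}[p^m]$; then $\mc{J}[p^m]/H$ is \'etale. Torsors under smooth groups over $O$ and $O[\epsilon]$ are trivial. Hence $H^1(O,\mc{J}[p^m])=\mc{J}(O)/p^m$, and $\delta_m(Q)$ lifts to some $\xi\in H^1(O,H)$. The isomorphism $H\simeq H'$ carries $\xi$ to a class whose image in $H^1(O,\mc{J}'[p^m])$ is $\delta_m(Q')$ for some $Q'$. This gives the first assertion.

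For a commutative group scheme $A$ over $\mc{O}_K$, let $D(A)$ be the kernel of the split surjection $H^1(O[\epsilon],A)\to H^1(O,A)$. An \'etale group has the same points over $O[\epsilon]$ and $O$, so
\[D(H)\xrightarrow{\ \sim\ }D(\mc{J}[p^m])=\Lie\mc{J}\otimes O/p^m.\]
The inverse of this map sends a tangent vector to its preimage under $p^m:\widehat{\mc{J}}\to\widehat{\mc{J}}$. It is therefore functorial in the formal group. Since $i_1\xi-i_0\xi\in D(H)$ maps to $\partial Q$, the second assertion follows.
\end{proof}

\subsection{Canonical curves}
If $X$ is projective with Jacobian $J$, the canonical map sends $X$ to the projective space of lines in $\Lie J=H^0(X,\Omega^1)^\vee$.

\begin{lemma}\label{canon}
Let $X,X'$ be projective curves of genus at least $2$ over $K$ with semistable reduction, and $\alpha:\pi_1(X)\to\pi_1(X')$ an isomorphism over $G_K$. Let $\beta:T_pJ\to T_pJ'$ be the induced map. Then $\Lie\beta$ carries the canonical image of $X$ onto that of $X'$.
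\end{lemma}

\begin{proof}
Enlarging $K$, choose $x_0\in X(K)$ and $x_0'\in X'(K)$, and use them to embed the curves in their Jacobians. Let $O$ be the strict henselization of a semistable model of $X$ at a generic point of the special fiber, $L$ its fraction field, and $x\in X(L)$ the tautological point. The ring $O$ is ind-\'etale over some $\mc{O}_K[t]$; put $\partial=d/dt$.

For $K_1/K$ finite, $\mc{O}_{K_1}\otimes_{\mc{O}_K}O$ is again a strictly henselian discrete valuation ring. So $F=\bar K\otimes_KL$ is a henselian valued field with divisible value group and separably closed residue field. In particular $G_F$ is a pro-$p$ group. The $\bar K$-linear extension of $\partial$ preserves the valuation ring of $F$. The homomorphism
\begin{equation}\label{bounded}
\partial:J'(F)\to\Lie J'\otimes F,\qquad(\partial Q)(\omega)=\langle Q^*\omega,\partial\rangle
\end{equation}
has \emph{bounded image}. Indeed, every $Q$ extends to an integral point of a fixed proper model of $J'$, and a nonzero multiple of each $\omega$ extends to that model.

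Write $\Delta,\Delta'$ for the geometric fundamental groups. Since $F$ contains $\bar K$, we have $\pi_1(X_F)=\Delta\times G_F$. The point $x$ gives a homomorphism $G_F\to\Delta$ whose image in $\Delta^{\rm ab}/p^m=J[p^m]$ is $\delta_m(x)$.

\smallskip
\emph{Claim. For every $m$ there is $x'_m\in X'(F)$ with $\delta_m(x'_m)=\beta\delta_m(x)$.}
\smallskip

Let $Y\to X_F$ be the cover defined by the subgroup of those $(d,\sigma)\in\Delta\times G_F$ for which $d$ maps to $\delta_m(x)(\sigma)$. It is geometrically connected and has an $F$-point $y$ over $x$. Let $Y'\to X'_F$ correspond to $Y$ under $\alpha$. We must show that $Y'(F)\ne\emptyset$.

\'Etale cohomology of these curves is the cohomology of their fundamental groups. So $\alpha$ carries $c_1(y)$ to a class $\eta$ in the middle term of
\[0\to\varprojlim_r\Pic(Y')/p^r\to\varprojlim_rH^2(Y',\mu_{p^r})\to T_p\Br(Y').\]
The degree of $\eta$ is a unit $u\in\Z_p^\times$. If $\eta$ dies in $T_p\Br(Y')$, then $Y'$ has a divisor, hence a closed point, of degree prime to $p$. That point is rational because $G_F$ is pro-$p$. Now $T_p\Br(Y')$ is torsion free. By restriction and corestriction, it suffices to show that a nonzero multiple of $\eta$ dies after a finite extension $F_1/F$.

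Choose $F_1$ killing $\delta_m(x)$. Over $F_1$, the covers $Y,Y'$ come from covers $Y_0,Y'_0$ defined over $\bar K$, with Jacobians $J_0,J'_0$. The K\"unneth formula gives
\[H^2(Y_{F_1},\mu_{p^r})=\Z/p^r\oplus H^1(F_1,J_0[p^r])\oplus H^2(F_1,\mu_{p^r}),\]
and similarly for $Y'$. A point $y_0\in Y_0(\bar K)$ has class $(1,0,0)$. With a suitable sign convention, a degree zero class $Q\in J_0(F_1)$ has class $(0,\delta_r(Q),0)$.

The isomorphism $\alpha$ respects this decomposition. On the middle term it acts by an isomorphism $\beta_0:T_pJ_0\to T_pJ'_0$, which is equivariant for semistable models of $J_0,J_0'$ over some finite extension $K_1/K$. Thus
\[\eta=(u,\ \beta_0\delta_r(y-y_0),\ 0)_r.\]
The point $y-y_0$ is defined over a finite extension of $K_1L$. Apply Lemma \ref{transfer} over this extension, with the zero derivation, to a multiple $e(y-y_0)$ lying in the identity component. It shows that $e\beta_0\delta_r(y-y_0)$ is the Kummer class of a point of $J'_0(F_1)$ for every $r$. Therefore $e\eta$ dies in $T_p\Br(Y'_{F_1})$, and the claim is proved.

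Now choose $e\geq 1$ with $ex\in\mc{J}(O)$, and let $Q'_m$ be the point given by Lemma \ref{transfer} for $Q=ex$. Then $ex'_m-Q'_m\in p^mJ'(F)$. Since \eqref{bounded} has bounded image,
\[\lim_m\partial x'_m=e^{-1}\lim_m\partial Q'_m=(\Lie\beta)\partial x.\]
Each $\partial x'_m$ lies on the affine cone over the canonical image of $X'$, hence so does the limit. The line spanned by $\partial x$ is a generic point of the canonical image of $X$. This proves one inclusion, and the other follows by symmetry.
\end{proof}

\begin{proof}[Proof of Proposition \ref{moch}]
Let $\alpha$ be the given isomorphism, and $Y\to X_{\bar K}$ a connected finite \'etale cover. The genus of $\bar Y$ is the multiplicity of the Hodge--Tate weight $0$ in $H^1(Y,\Q_p)$, so $\alpha$ preserves the genera of all covers. By the Riemann--Hurwitz formula, it preserves the property that a cover of $Y$ is unramified at the cusps. If $Y'$ corresponds to $Y$, we thus get an isomorphism $\pi_1(\bar Y)\simeq\pi_1(\bar Y')$, and it extends to the fundamental groups of models over a finite extension of $K$.

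Let $Y$ run over the covers defined by sufficiently small characteristic open subgroups. Then $\bar Y$ and $\bar Y'$ are non-hyperelliptic of genus at least $3$, so they are isomorphic to their canonical images. Lemma \ref{canon} gives isomorphisms $f_Y:\bar Y\to\bar Y'$.

By functoriality of $\Lie\beta$ with respect to norm maps, the $f_Y$ commute with the maps in the tower. By transport of structure, $f_Y\circ\gamma=\alpha(\gamma)\circ f_Y$ for $\gamma\in\pi_1(X)$. In the limit we get an $\alpha$-equivariant isomorphism between the function fields of the universal covers. Taking invariants gives $K(X)\simeq K(X')$. This respects the cusps, which are exactly the places ramified in the universal cover.
\end{proof}

\section{Constructing the family modulo $p$}\label{modp}

We consider the following condition on an $\Out(\Delta)$-torsor $P$ on $S$.
\begin{quote}
$(*)$ The monodromy of $P$ on $\Delta^{\rm ab}/3$ is trivial, and $P$ has a realization $X_s$ at every closed point $s$, with $\bar X_s$ of genus at least $2$.
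\end{quote}
In this section $P$ satisfies $(*)$, and $S$ is an affine curve with a rational point $s_0$. Choose a ring $R=\mc{O}_k[1/3d]$ and an affine model $\mc{S}$ of $S$ over $R$ which is the complement of a finite \'etale divisor in a smooth, proper curve. Enlarging $d$, assume that $s_0\in\mc{S}(R)$ and that $X_{s_0}$ has good reduction over $R$.

\subsection{Spreading out}

\begin{lemma}\label{pro3}
Let $\rho$ be a homomorphism from $\pi_1(S)$ to a pro-$3$ group. If $\rho\circ s_0$ is unramified over $R$, then $\rho$ factors through $\pi_1(\mc{S})$.
\end{lemma}

\begin{proof}
The map $\rho$ factors through $\pi_1(S_{\bar k})^{(3)}\rtimes G_k$, where the splitting is given by $s_0$. By \cite[XIII, 4.3, 4.4]{sga1}, the corresponding quotient of $\pi_1(\mc{S})$ is $\pi_1(S_{\bar k})^{(3)}\rtimes\pi_1(\Spec R)$. The kernel of the map between these two groups is killed by $\rho$.
\end{proof}

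For the rest of the section, fix a prime $v$ of $R$ with $k_v=\Q_p$. Let $C$ be the fiber of $\mc{S}$ at $v$, a curve over $\F_p$.

\begin{lemma}\label{spread}
The curve $X_s$ has good reduction at every place of $k(s)$ over $v$ at which $s$ is integral. The torsor $P^{(p')}$ extends to a torsor $\mc{P}$ on $\mc{S}\otimes R_{(v)}$.
\end{lemma}

\begin{proof}
By $(*)$ the monodromy of $P^{(3)}$ is a pro-$3$ group, so $P^{(3)}$ extends to $\mc{S}$ by Lemma \ref{pro3}. The first assertion follows from Theorem \ref{known}(c). It implies that $s^*P^{(p')}$ is unramified at these places.

A finite quotient of $P^{(p')}$ extends to $\mc{S}_V$ for some nonempty open $V\subseteq\Spec R$. We have just checked the hypothesis of Theorem \ref{known}(e) for the horizontal curves in $\mc{S}_{V\cup\{v\}}$. The vertical curves meeting $\mc{S}_V$ are contained in it, so there is nothing to check for them.
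\end{proof}

\subsection{A generic realization}
Write $\mc{S}=\Spec A$. Let $B$ be the perfection of $A/v$, and $\kappa_0$ its fraction field. By smoothness, $A\to B$ lifts to a homomorphism of $R$-algebras $\tau:A\to W(B)$. It defines a point $\eta\in\mc{S}(W(\kappa_0))$. Put $K_0=W(\kappa_0)[1/p]$.

\begin{proposition}\label{generic}
The torsor $P$ has a realization at $\eta\in S(K_0)$.
\end{proposition}

\begin{proof}
We first find a realization over a larger field. Choose distinct closed points $z_1,z_2,\dots$ of $C$, with residue fields $\F_i$. Composing $\tau$ with $W(B)\to W(\F_i)$ gives points $\tau_i\in\mc{S}(W(\F_i))$. By Hensel's lemma there are points $s_i\in\mc{S}(W(\F_i))$, algebraic over $k$, with $s_i\equiv\tau_i$ modulo $p^i$.

Fix a non-principal ultrafilter. Let $\kappa$ be the ultraproduct of the $\F_i$ and $O$ that of the $W(\F_i)$. Then $\kappa$ is a perfect field, $O$ is a valuation ring, and Witt coordinates define a homomorphism $O\to W(\kappa)$. A nonzero function on $C$ has finitely many zeros, so evaluation at the $z_i$ embeds $\kappa_0$ in $\kappa$. By the choice of the $s_i$, the point $(s_i)\in\mc{S}(O)$ maps to $\eta\in\mc{S}(W(\kappa))$.

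Let $\mc{H}$ be the moduli scheme over $\Z[1/3]$ of curves in $\mc{M}$ of genus at least $2$ with a basis of the $3$-torsion of the Jacobian of the completion. By $(*)$ and Lemma \ref{spread}, the curves $X_{s_i}$ give points $h_i\in\mc{H}(W(\F_i))$. For a set of indices in the ultrafilter they lie in one affine open subset, so they define a point of $\mc{H}(O)$.

The given realizations lift $(s_i,h_i)$ to the finite $S\times\mc{H}$-schemes $I_N\times_{\mc{M}}\mc{H}$, compatibly in $N$. In the ultraproduct we get compatible points of these schemes over the fraction field of $O$. They lie over an $O[1/p]$-point of $S\times\mc{H}$, and $O[1/p]$ is integrally closed, so they are defined over $O[1/p]$. Mapping them to
\[K=W(\bar\kappa)[1/p],\]
we obtain a realization of $P$ at $\eta_K$.

By Proposition \ref{moch}, any two realizations at $\eta_K$ are isomorphic. In other words, if $I_{N,\eta}$ denotes the fiber of $I_N$ over $\eta$, which is a $K_0$-scheme, then $\varprojlim_NI_{N,\eta}(K)$ consists of exactly one point. This point is fixed by $\Aut(\bar\kappa/\kappa_0)$. Since $\kappa_0$ is perfect, the fixed field of this group in $\bar\kappa$ is $\kappa_0$, and so its fixed field in $K$ is $K_0$. Hence the point is defined over $K_0$.
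\end{proof}

\begin{proposition}\label{family}
There is a family of hyperbolic curves $\mc{X}\to C$ with the following property. If $s\in\mc{S}(\Z_p)$ is algebraic over $k$ and reduces to $z\in C(\F_p)$, then the reduction of $X_s\otimes\Q_p$ is isomorphic to $\mc{X}_z$. Moreover $P^{(p')}_{\mc{X}}\simeq\mc{P}|_C$.
\end{proposition}

\begin{proof}
The curve given by Proposition \ref{generic} has good reduction, by Lemma \ref{spread} and Theorem \ref{known}(c). Its special fiber is a hyperbolic curve over $\kappa_0$ whose prime-to-$p$ torsor is $\mc{P}|_{\kappa_0}$. This curve is defined over $\F_p(C)^{1/p^a}$ for some $a$.

Pull it back by the $a$-th power of the absolute Frobenius, which does not change \'etale torsors. We obtain a curve over $\F_p(C)$ whose prime-to-$p$ torsor is the generic fiber of $\mc{P}|_C$. By Theorem \ref{known}(c), it extends to a family $\mc{X}\to C$. The isomorphism of torsors extends too, since $C$ is normal.

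Finally, $\mc{X}_z$ and the reduction of $X_s$ both have prime-to-$p$ torsor $\mc{P}_z$. By Theorem \ref{known}(b) they are isomorphic as schemes, hence over $\F_p$.
\end{proof}

\section{Algebraicity}\label{alg}

Let $M$ be the moduli scheme over $\Z[1/3]$ of smooth, projective curves with a basis of the $3$-torsion of the Jacobian. We let the genus range over the finitely many values $g\ge2$ occurring in $\mc{M}$. Let $M\to M^c$ be the finite map to the coarse moduli scheme without level structure. If $P$ satisfies $(*)$, we have a map of sets
\[m:S(\bar k)\to M^c(\bar k),\qquad m(s)=[\bar X_s].\]

\begin{definition}
Such a map is \emph{algebraic} if, over some dense open $U\subseteq S$, its graph lies in a closed subset of $U\times M^c$ which is quasi-finite over $U$.
\end{definition}

This can be checked after a dominant, generically finite base change, and in particular after enlarging $k$.

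\begin{lemma}\label{shaf}
Let $T$ be an integral scheme, flat and of finite type over $\Z[1/3]$. Let $\mc{C}\to T$ be the complement of a finite \'etale divisor in a smooth, proper curve $\bar{\mc{C}}$ with geometrically connected fibers. After shrinking $T$, there is a closed subset $Z\subseteq\mc{C}\times M$, quasi-finite over $\mc{C}$, which contains the graph of every morphism $h:\mc{C}_t\to M$ with nonzero differential, for every geometric point $t$ of $T$.
\end{lemma}

\begin{proof}
Let $\bar M$ be the normalization in $M$ of the stack of stable curves. It is a projective scheme over $\Z[1/3]$, and $h$ extends to $\bar h:\bar{\mc{C}}_t\to\bar M$. The corresponding stable curve has nonzero Kodaira--Spencer class. In this situation, and in any characteristic, Szpiro's inequality \cite{szp} bounds the self-intersection of the relative dualizing sheaf in terms of the genus of the fibers, the genus of the base and the number of singular fibers.

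This self-intersection is the degree of $\bar h^*(12\lambda-\delta)$. The class $12\lambda-\delta$ is ample on $\bar M_\Q$ \cite{ch}, hence outside finitely many characteristics. After shrinking $T$, the maps $\bar h$ therefore form a constructible subset of a $T$-scheme of morphisms of finite type. By the theorem of Parshin and Arakelov \cite{ara}, a curve in characteristic $0$ carries only finitely many non-isotrivial smooth families of a given genus $\geq 2$. So the generic fiber of this constructible set is finite.

Let $\bar Z\subseteq\bar{\mc{C}}\times\bar M$ be the closure of the union of the graphs. This union is constructible, so $\bar Z\to\bar{\mc{C}}$ is finite over the generic point of $T$, and hence over a dense open subset of $T$. Take $Z=\bar Z\cap(\mc{C}\times M)$.
\end{proof}

\begin{proposition}\label{algcurve}
If $S$ is a curve and $P$ satisfies $(*)$, then $m$ is algebraic.
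\end{proposition}

\begin{proof}
We may assume that we are in the situation of Section \ref{modp}, and that Lemma \ref{shaf} gives a set $Z$ for $\mc{S}\to\Spec R$. Let $Z'\subseteq\mc{S}\times M^c$ be the union of the image of $Z$ and the graph of the constant map defined by the smooth model of $\bar X_{s_0}$. It is closed, and quasi-finite over $\mc{S}$.

Let $s\in S(\bar k)$. The pair $(s,m(s))$ extends to a morphism
\[j:\Spec\mc{O}_{k(s)}[1/d']\to\mc{S}\times M^c\]
for some $d'$. Let $w$ be a closed point of the source with $k(s)_w=\Q_p$, and $v$ the prime of $R$ below it. Let $z\in C(\F_p)$ be the reduction of $s$. The family $\bar{\mc{X}}\to C$ of Proposition \ref{family} has trivial monodromy modulo $3$. It gives a morphism $f:C\to M$, and $j(w)$ is the image of $(z,f(z))$.

If $f$ is constant, then $m(s)$ and $m(s_0)$ have the same reduction, so $j(w)\in Z'$. Otherwise $f=h\circ\mathrm{Fr}^a$, where $\mathrm{Fr}$ is the absolute Frobenius of $C$ and $h$ has nonzero differential. We have no control on $a$, but $z$ is an $\F_p$-point, so $f(z)=h(z)$. Again $j(w)\in Z'$.

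There are infinitely many such $w$, and $j^{-1}(Z')$ is closed. Hence $(s,m(s))\in Z'$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem A]
Let $P$ be the torsor of $E$. It is enough to find a realization at the generic point. Indeed, it then extends to $S$ by Theorem \ref{known}(d), and it is unique by Theorem \ref{known}(a). So we may shrink $S$ at will, and assume that a realization $X_s$ exists at every closed point.

\smallskip
\emph{Step 1: reduction to $(*)$.} Choose a characteristic open subgroup $\Delta_1\subseteq\Delta$ so small that, for each type occurring in $\mc{M}$, the associated cover $Y\to X$ has genus at least $2$ and ramifies over every cusp. Let $M^c$ be the coarse moduli scheme of Section \ref{alg} for the group $\Delta_1$. The rule $X\mapsto[\bar Y]$ defines a morphism $\mu:\mc{M}_k\to M^c_k$. It is quasi-finite, because $X$ is recovered from $\bar Y$ and a subgroup of the finite group $\Aut\bar Y$.

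Choose an open subgroup $E_1\subseteq E$ with $E_1\cap\Delta=\Delta_1$ which acts trivially on $\Delta_1^{\rm ab}/3$. It is an extension of $\pi_1(S_1)$ by $\Delta_1$, for a connected finite \'etale cover $S_1\to S$. Its torsor satisfies $(*)$, and the associated map $m$ sends a point over $s$ to $\mu(X_s)$.

Suppose that $m$ is algebraic. After shrinking $S$, the points $(s,\mu(X_s))$ then lie in a closed subset of $S\times M^c$ which is quasi-finite over $S$. Its inverse images in the schemes $I_N$ attached to $P$ satisfy the hypothesis of Lemma \ref{hilb}. By that lemma and Lemma \ref{fine}, $P$ has a realization at the generic point.

It remains to show that $m$ is algebraic whenever $(*)$ holds. For curves this is Proposition \ref{algcurve}, so the theorem is now proved when $\dim S=1$.

\smallskip
\emph{Step 2: algebraicity in higher dimension.} Assume $(*)$, and argue by induction on $\dim S$. After shrinking, there is a fibration $S\to T$ which is the complement of a finite \'etale divisor in a smooth, proper curve with geometrically connected fibers. After an \'etale base change on $T$, it has a section $\sigma$. Spreading out over $\Z$ and shrinking $T$, Lemma \ref{shaf} gives a closed subset $Z\subseteq S\times M$, quasi-finite over $S$.

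Let $t$ be a closed point of $T$. By the case of curves, $P|_{S_t}$ comes from a family over $S_t$. Its fibers are the curves $X_s$, by Theorem \ref{known}(a). So $m$ is induced on $S_t$ by a morphism $S_t\to M$. Either the graph of this morphism lies in $Z$, or the morphism is constant and $m=m(\sigma(t))$ on $S_t$. By induction $m\circ\sigma$ is algebraic, hence so is $m$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Let $Q_i$ be the torsor on $Y$ defined by the $i$-th universal curve, and $P_i$ its pullback to $S$ along $\varphi$. The pullbacks of $P_i$ and $Q_i$ to $Y_\varphi$ are isomorphic. A lift $y\in Y_\varphi(k(s))$ of a closed point $s$ thus gives a realization of $P_i$ at $s$. By Theorem A, $P_i$ comes from a family $X_i\to S$. By Theorem \ref{known}(a), $X_{i,s}$ is isomorphic to the $i$-th curve attached to $y$.

The families $X_i$ define a section of $S\times\prod\mc{M}_{g_i,[n_i]}\to S$. Let $Y^0$ be the pullback of $Y$ along this section. It is a quasi-finite $S$-scheme, and we have just seen that $Y^0\times_YY_\varphi$ has a $k(s)$-point over every closed point $s$. By Lemma \ref{hilb}, it has a generic section. In the finite case $Y^0\times_YY_\varphi$ is a limit of finite $S$-schemes, so this section extends to $S$ by normality. For the last statement, take $Y=S\times\mc{M}_{g,n}$.
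\end{proof}

\begin{proof}[Proof of Corollary A]
By Theorem B it suffices to show that no specialization of $\varphi$ is cuspidal. We detect cuspidal sections by weights.

Choose a characteristic open subgroup $\Delta_1\subseteq\Delta$ such that, for every singular stable curve of type $(g,n)$, the dual graph of the associated admissible cover contains a loop. This is possible because there are finitely many topological types. For each of them it suffices that all vertex groups have non-cyclic image in $\Delta/\Delta_1$, since every vertex of the cover then meets at least two edges.

Let $\mc{M}'\to\mc{M}_{g,n,k}$ be a connected finite \'etale cover over which the corresponding cover of the universal curve is defined and has trivial monodromy modulo $3$. Let $V$ be the local system $\Delta_1^{\rm ab}\otimes\Q_3$ on $\mc{M}'$. Replacing $S$ by a finite \'etale cover, we may pull $V$ back along $\varphi$.

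Every specialization is geometric or cuspidal. So, after a finite extension of $k(s)$, the representation $V_s$ has a filtration whose graded pieces are $\Q_3^{r(s)}$, the rational Tate module of an abelian variety, and a power of $\Q_3(1)$ \cite[Expos\'e IX]{sga7}. In the geometric case $r(s)=0$. In the cuspidal case $r(s)$ is the first Betti number of the dual graph, so it is positive. At any place not dividing $3$ where $V_s$ is unramified, $r(s)$ is the number of Frobenius eigenvalues which are roots of unity.

Suppose that $\varphi$ is open. The image of $\pi_1(S)$ in $\mathrm{GL}(V)$ has open Frattini subgroup, so by Hilbert's theorem it equals the image of $G_{k(s_0)}$ for some closed point $s_0$. If $r(s_0)>0$, then $V$ has a trivial subquotient for an open subgroup of $\pi_1(\mc{M}')$. This is impossible, as one sees at any closed point of $\mc{M}'$. Under either hypothesis, then, there is a point $s_0$ with $r(s_0)=0$.

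Let $s_1$ be any other closed point. Passing to the normalization of a curve through both points and enlarging $k$, we may assume that $S$ is an affine curve and $s_0,s_1\in S(k)$. Since $V_{s_0}$ comes from a smooth curve, Lemma \ref{pro3} extends $V$ to a model $\mc{S}$, on which we may assume both points integral.

Choose distinct primes $v_0,v_1$ of the base, and a finite map $S\to\mathbb{A}^1$ which is \'etale at $s_0$ and $s_1$. Hilbert's theorem with weak approximation gives a closed point $s$ which is congruent to $s_i$ at some place over $v_i$, for $i=0,1$. Comparing Frobenius eigenvalues at these two places, we get $r(s_1)=r(s)=r(s_0)=0$.
\end{proof}

\begin{proof}[Proof of Corollary B]
Let $K$ be the base field, and suppose that a Galois section $\sigma$ of $X$ is neither geometric nor cuspidal. As in the proof of \cite[Theorem B]{bre}, Tamagawa's argument and Faltings' theorem allow us to replace $X$ by a neighbourhood of $\sigma$ such that $\bar X$ has genus $g\ge2$ and $\bar X(K)=\emptyset$. Write $K=k(S)$ and spread $X$ out to a family $\mc{X}\to S$. After shrinking $S$, its closed fibers are \'etale covers of specializations of the original curve, so they satisfy the section conjecture.

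By the weight argument of \cite[Corollary 3.4]{bre}, the map $G_K\to\pi_1(\bar{\mc{X}})$ induced by $\sigma$ kills the inertia group of every divisor of $S$. By purity it factors through a section $\varphi:\pi_1(S)\to\pi_1(\bar{\mc{X}})$.

Let $s$ be a closed point. A compatible system of roots of local parameters at $s$ lifts $G_{k(s)}\to\pi_1(S)$ to $G_K$. Composing with $\sigma$, we get a Galois section of $\mc{X}_s$ which lifts the specialization of $\varphi$. It is geometric or cuspidal, so $\varphi$ is geometric at $s$. Theorem B applies to the finite morphism $\bar{\mc{X}}\to S\times\mc{M}_{g,1}$ and gives a point of $\bar X(K)$, a contradiction.
\end{proof}

\end{document}
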